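\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\V{\mathcal{V}}
\def\N{\mathcal{N}}
\def\D{\mathcal{D}}
\def\B{\mathcal{B}}
\def\ty{\mathfrak{t}}
\def\ee{\varepsilon}
\def\one{{\bf 1}}
\def\Cox{\hfill\Box}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\rad}{rad}

\begin{document}
\title[Two powerful numbers]{Sums of two powerful numbers obey an asymptotic law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We settle a problem raised by Erd\H{o}s in 1976 by showing that the number of integers up to $x$ which are sums of two powerful numbers is asymptotic to
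$Cx(\log\log x)^{2^{2/3}-1}/(\log x)^{1-2^{-1/3}}$ for a constant $C>0$. In particular, the order of magnitude conjectured by Blomer and Granville is correct. The proof passes through a random sumset model, in which independent uniform elements of a finite abelian group are added with all possible signs. The estimates are quenched, meaning that the number of summands is fixed before any averaging is done.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and motivation}

A positive integer is {\bf powerful} if it is divisible by the square of each of its prime factors. Let $\V$ be the set of sums of two powerful numbers, and let $V(x):=|\V\cap[1,x]|$. Powerful numbers outnumber squares only by a constant factor, and by Landau's theorem there are asymptotically $cx/\sqrt{\log x}$ sums of two squares up to $x$. Erd\H{o}s~\cite{Er} conjectured that $V(x)$ satisfies the same formula with a different constant.

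Odoni~\cite{Od} disproved this. Baker and Br\"udern~\cite{BB} then showed that $\V$ has density zero, and Blomer~\cite{Bl} found the correct power of $\log x$. Throughout the paper we write
$$z:=2^{2/3},\qquad \kappa:=\frac z2=2^{-1/3},\qquad \ell:=\log\log x,\qquad
\N:=\frac{x\,\ell^{\,z-1}}{(\log x)^{1-\kappa}}\,.$$
Thus $1-\kappa=0.206\ldots$. The sharpest earlier result known to us is the following; it is not used in our proofs.

\begin{thm}[Blomer and Granville~\cite{BG}]
There is a constant $A$ such that $\ell^{-A}\N\ll V(x)\ll\N$.
\end{thm}

Blomer and Granville conjectured that the upper bound gives the true order.

The problem is really one about sumsets. Every powerful number has the form $a^3u^2$, so $\V$ is the union of the value sets of the forms $a^3u^2+b^3v^2$. A product of $k$ split primes is represented by a given form when the class of the form is one of the $2^k$ signed sums of the classes of the primes. The subset sums of the cycle lengths of a random permutation present a similar picture. They were studied by Pemantle, Peres and Rivin~\cite{PPR}, whose approach we adapt.

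\subsection{Main results}

\begin{thm}[Main result]\label{th:main}
There is a constant $C>0$ such that, as $x\to\infty$,
$$V(x)\sim C\,\frac{x\,(\log\log x)^{2^{2/3}-1}}{(\log x)^{1-2^{-1/3}}}\,.$$
\end{thm}

The proof also describes a typical member of $\V$. The letter $d$ always denotes a positive squarefree integer, and $\omega(n)$ is the number of distinct prime factors of $n$. Let $\V_d$ be the set of sums $A+B$ in which $A$ and $B$ are powerful and $AB/d$ is a square. Then $\V=\bigcup_d\V_d$.

\begin{thm}[typical sums]\label{th:typical}
All but $o(V(x))$ of the integers $n\in\V\cap[1,x]$ have $\omega(n)=(\kappa+o(1))\ell$ and lie in exactly one of the sets $\V_d$, with $d=(\log x)^{\kappa\log z+o(1)}$. Here $\kappa\log z=0.366\ldots$.
\end{thm}

Behind both theorems is a model in which the classes of the primes are independent. Write $H[M]$ for the $M$-torsion of an abelian group $H$, and put $F(u):=1-e^{-u}$.

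\begin{thm}[signed sum model]\label{th:model}
Consider a sequence of triples $(H,S,k)$, where $H$ is a finite abelian group, $S=-S\subseteq H$ and $k\to\infty$. Suppose that $|H/2H|$ and $2^k|S|/|H|$ stay bounded, and that $|H[M]|=o(2^k)$ for each fixed $M$. If $g_1,\ldots,g_k$ are independent and uniform on $H$, then
$$\P\left(\text{some sum }\pm g_1\pm\cdots\pm g_k\text{ lies in }S\right)
=\frac1{|H/2H|}\sum_{c\in H/2H}F\left(\frac{2^{k-1}|S\cap c|}{|2H|}\right)+o(1).$$
\end{thm}

This is a variant of the Poisson law of Erd\H{o}s and Hall~\cite{EH} for random subset sums (see also~\cite{ER,MT}), and we claim no novelty for its method of proof.

\subsection{Discussion}

The passage from integers to the model rests on the Siegel--Walfisz theorem, which we need both for Dirichlet characters and in the following form. It is the standard consequence of the zero-free region for Hecke $L$-functions and Siegel's theorem, since the real characters of $\Pic(\mathcal O)$ are genus characters; see~\cite[Chapter~5]{IK}.

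\begin{lem}[Siegel--Walfisz]\label{lem:SW}
Fix $A>0$. Let $\mathcal O$ be an imaginary quadratic order whose discriminant is at most $(\log X)^A$ in absolute value. Then each class of $\Pic(\mathcal O)$ contains
$\mathrm{li}(X)/|\Pic(\mathcal O)|+O_A(X(\log X)^{-A})$
invertible prime ideals of norm at most $X$.
\end{lem}

Here is the heuristic for Theorem~\ref{th:main}. The $k$ prime factors of an integer all split in $\Q(\sqrt{-d})$ with probability $2^{-k}$. The group attached to $\V_d$ has order about $d^{3/2}2^{-\omega(d)}$, and about $z^kk^{z-1}$ values of $d$ make this smaller than $2^k$. The integer should therefore lie in $\V$ with probability of order $\kappa^kk^{z-1}$. Since $k$ is roughly Poisson with mean $\ell$, the factor $\kappa^k$ tilts the mean to $\kappa\ell$, and the total is of order $\N/x$.

Plain moments do not detect this. The mean number of representations of an integer as a sum of two powerful numbers is of order one, but almost all of that mean comes from a negligible part of $\V$. This is the lottery effect of~\cite{PPR}, and we use the remedy found there. We hold the number of summands near a prescribed value, compare $2^k$ with the size of the ambient set, and transfer the result from an independent model by a coupling. With $k$ fixed, the relevant sets $\V_d$ turn out to be almost disjoint, so their sizes may be added.

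The comparison of $2^k$ with a class number already appears in~\cite{Bl,BG}, and Green and Soundararajan~\cite{GrS} condition on the number of prime factors in their study of the forms $u^2+dv^2$. An asymptotic formula needs two further things. First, the small prime factors of $n$ are not equidistributed, yet each must be shown to double the sumset. We achieve this by absorbing them into the target set $S$. Second, all the signed sums lie in one coset of $2H$, so the answer depends on the $4$-rank of the class group. We need a limit law for this rank, with extra local data, when $d$ has abnormally many prime factors. Our proof of it draws on ideas of Gerth~\cite{Ge}, Heath-Brown~\cite{HB}, Fouvry and Kl\"uners~\cite{FK}, Smith~\cite{Sm} and Wood~\cite{Wo}.

We obtain $C$ as the sum of a convergent series and do not evaluate it. We also give no rate of convergence.

\section{Estimates for the signed sum model}

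\noindent{\sc Proof of Theorem}~\ref{th:model}:
Because $S=-S$, we may require the sign of $g_k$ to be positive. The sums are then
$$Y_v=g_0+\sum_{i<k}v_ih_i,\qquad v\in\{0,1\}^{k-1},$$
where $g_0:=g_1+\cdots+g_k$ and $h_i:=-2g_i$. These variables are independent, $g_0$ is uniform on $H$, and each $h_i$ is uniform on $2H$. Condition on $g_0$ lying in a coset $c$, and put $\lambda:=2^{k-1}|S\cap c|/|2H|$, which is bounded. By the method of moments, it is enough to show that the $r$th factorial moment of $\#\{v:Y_v\in S\}$ is $\lambda^r+o(1)$ for each $r$.

Write $r$ distinct vectors $v$ as the rows of a matrix, adjoin a column of ones, and let $\Gamma\subseteq\Z^r$ be the lattice spanned by the columns. There are $O_r(1)$ possible lattices. For a proportion $1-o(1)$ of the $r$-tuples we have $\Gamma=\Z^r$, and then the $r$ sums are independent and uniform on $c$. These tuples contribute $\lambda^r+o(1)$.

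Now fix another lattice $\Gamma$, of rank $a$. Choose $a$ coordinates onto which it projects injectively, and let $\Gamma'\subseteq\Z^a$ be the image. Let $M$ be the index of $\Gamma'$, and let $b$ be the number of its elementary divisors that exceed one. The $a$ chosen sums are jointly uniform on a coset of a subgroup of $(2H)^a$ of index at most $|H[M]|^b$. The contribution of $\Gamma$ is therefore at most
\begin{equation}\label{eq:lattice}
\lambda^a\,|H[M]|^b\left(2^{-a}\,|\Gamma\cap\{0,1\}^r|\right)^{k-1}.
\end{equation}

If $b\ge1$, then $\Gamma'$ has dimension $a-b$ modulo some prime, so it contains at most $2^{a-b}$ zero-one vectors. Hence \eqref{eq:lattice} is $O((|H[M]|/2^k)^b)=o(1)$.

If $b=0$, then $a<r$. Suppose that $\Gamma$ contained $2^a$ zero-one vectors. Each unchosen coordinate would be a linear form in the chosen ones, taking only the values $0$ and $1$ on $\{0,1\}^a$. Such a form is either zero or a coordinate. The column of ones excludes the first possibility, and distinctness of the rows excludes the second. Hence \eqref{eq:lattice} is $O((1-2^{-a})^k)=o(1)$.
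$\Cox$

\medskip
The next device makes the large prime factors of an integer independent. Given $X$ and fixed $\ee\in(0,1)$ and $A\ge2$, put $Y:=\exp((\log X)^\ee)$ and $\beta:=(\log X)^{-A-1}$. Cut $(Y,\infty)$ into the intervals $(Y(1+\beta)^i,Y(1+\beta)^{i+1}]$. A {\bf box} is a set of integers $n_0p_1\cdots p_j$, where $n_0$ is fixed and has no prime factor above $Y$, and the $p_i$ range over the primes of $j$ distinct fixed intervals. Different boxes are disjoint. For a uniform element of a box, the $p_i$ are independent.

\begin{lem}\label{lem:box}
All but $O(X(\log X)^{-A})$ integers up to $X$ lie in boxes contained in $[1,X]$.
\end{lem}

\noindent{\sc Proof:}
An integer in no box has two prime factors, possibly equal, in the same interval $I$. The number of these is at most $X\sum_I(\sum_{p\in I}1/p)^2\ll\beta X\log X$, the sum being over intervals that meet $[1,X]$. An integer up to $X$ whose box leaves $[1,X]$ is at least $X(1+\beta)^{-\log X}$.
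$\Cox$

\medskip
We will often use Shiu's bound~\cite{Sh}. If $f\ge0$ is multiplicative and at most $B$ on prime powers, $q\le X^{1/2}$ and $(a,q)=1$, then
\begin{equation}\label{eq:shiu}
\sum_{\substack{n\le X\\ n\equiv a\ (q)}}f(n)\ll_B\frac X{\varphi(q)\log X}\exp\Big(\sum_{p\le X,\ p\nmid q}\frac{f(p)}p\Big).
\end{equation}

\section{From powerful numbers to signed sums}

Let $K:=\Q(\sqrt{-d})$, with quadratic character $\chi_d$, discriminant $\Delta$, class group $\Cl$ and class number $h_d$. Let $K^1$ and $T_p$ be the groups of elements of norm one in $K$ and in $K\otimes\Q_p$, and let $T_p^0$ be the maximal compact subgroup of $T_p$. If $p$ splits, then $T_p/T_p^0$ is infinite cyclic with generator $\varpi_p=(p,p^{-1})$. Otherwise $T_p=T_p^0$.

For $\theta$ of norm one put $\alpha_\pm(\theta):=(2\pm(\theta+\bar\theta))/4$. If $\theta=u+v\sqrt{-d}$, then
\begin{equation}\label{eq:alpha}
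\alpha_++\alpha_-=1,\qquad \alpha_+\alpha_-=dv^2/4 .
\end{equation}
For $e\ge0$ define
$$\Theta_p(e):=\left\{\theta\in T_p:\ e+v_p(\alpha_\pm(\theta))\in\{0,2,3,\ldots,\infty\}\text{ for both signs}\right\}.$$
This set is open and closed, and is stable under $\theta\mapsto-\theta$ and $\theta\mapsto\theta^{-1}$. For $\theta\in\Theta_p(e)$ the element $p^e\theta$ is integral, since its trace and norm are. In particular $\Theta_p(e)$ is compact. We have
\begin{equation}\label{eq:local}
n\in\V_d\iff\text{some }\theta\in K^1\setminus\{\pm1\}\text{ lies in }\Theta_p(v_p(n))\text{ for every }p .
\end{equation}
Indeed, $\theta$ gives the representation $n=n\alpha_++n\alpha_-$, and a representation $n=A+B$ arises from $\theta=(A-B+2\sqrt{-AB})/n$.

For odd $p$ and $e\le1$, these sets can be read off from~\eqref{eq:alpha}.
\begin{enumerate}[(a)]
\item If $p\nmid d$, then $\Theta_p(0)=T_p^0$. For $\theta\in T_p^0$, one of $\alpha_\pm$ is a unit and their product has even or infinite valuation.
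\item If $p\mid d$, then $\Theta_p(0)$ is defined by $p\mid v$. It is the kernel of the surjective homomorphism $T_p\to\Z/p\Z$ given by $\theta\mapsto v/u$.
\item The set $\Theta_p(1)$ is defined by $v_p(\alpha_\pm)=-1$. It equals $\varpi_pT_p^0\cup\varpi_p^{-1}T_p^0$ if $p$ splits, and is empty otherwise.
\end{enumerate}

The {\bf core} of $n$ is the product $s$ of the $p^{v_p(n)}$ for which $p=2$ or $v_p(n)\ge2$. Thus $n=sm$, with $m$ squarefree and prime to $2s$. For the rest of this section, $s$ is a core and $d>3$.

For $p\nmid2s$ let $U_p:=\Theta_p(0)$. For $p\mid2s$ let $U_p$ be the stabilizer of $\Theta_p(v_p(s))$ in $T_p^0$. Each $U_p$ is an open subgroup containing $-1$. Let $\T$ be the restricted product of the $T_p$ with respect to the $T_p^0$, and put
$$U:=\prod_pU_p,\qquad H:=\T/K^1U,\qquad \Theta:=\prod_{p\mid2s}\Theta_p(v_p(s))/U_p .$$
We write $H$ additively. Let $\iota:\Theta\to H$ be the natural map, and for split $p\nmid2s$ let $g_p\in H$ be the class of $\varpi_p$. The data at a prime $p\mid2s$ depend only on $s$ and the class of $d$ in $\Q_p^\times/\Q_p^{\times2}$. In particular $|\Theta|=O_s(1)$. Also $\iota(\Theta)=-\iota(\Theta)$.

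\begin{lem}\label{lem:criterion}
Let $n=sm$ have core $s$, with $m>1$. Then $n\in\V_d$ if and only if every $p\mid m$ splits in $K$ and some sum $\sum_{p\mid m}\pm g_p$ lies in $\iota(\Theta)$.
\end{lem}

\noindent{\sc Proof:}
By (a)--(c), the condition says that $\prod_p\Theta_p(v_p(n))$, which is a union of cosets of $U$, meets $K^1$. This product does not contain $\pm1$, because $m>1$. Now apply~\eqref{eq:local}.
$\Cox$

\medskip
For bounds uniform in $s$ we use the quotient $H^0$ of $H$ obtained by replacing $U_p$ with $T_p^0$ for $p\mid2s$. Let $\tau$ be the divisor function, and let $\rad(s)$ be the product of the primes dividing $s$.

\begin{lem}\label{lem:size}\
\begin{enumerate}[(i)]
\item The groups $H$ and $H^0$ are quotients of Picard groups of orders of discriminant $O_s(d^3)$ and $O(d^3)$ respectively. The two primes above a split $p\nmid2s$ map to $\pm g_p$.
\item We have $|H|=c\,d^{3/2}2^{-\omega(d)}L(1,\chi_d)$, where $c>0$ depends only on $s$ and the classes of $d$ in $\Q_p^\times/\Q_p^{\times2}$ for $p\mid2s$. Moreover $|H[M]|\ll_{s,M}h_d$.
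\item We have $|H^0|\gg d^{3/2}2^{-\omega(d)}L(1,\chi_d)/\rad(s)$. The image of $\Theta$ in $H^0$ has at most $\tau(s^2)$ elements.
\end{enumerate}
\end{lem}

\noindent{\sc Proof:}
By Hilbert's Theorem~90, the map $a\mapsto a/\bar a$ takes the finite ideles of $K$ onto $\T$, and takes $K^\times$ onto $K^1$. If $a$ is a local unit of the order of conductor $f$, then $a/\bar a\equiv1\pmod f$. This gives (i), with $f=d$ for $H^0$, and with $f$ equal to $d$ times a power of $2s$ depending only on $s$ for $H$.

Put $T^0:=\prod_pT_p^0$. We have $a/\bar a\in T^0$ exactly when the ideal of $a$ equals its conjugate. By genus theory, $\T/K^1T^0\cong\Cl/\Cl[2]$, a group of order $h_d2^{1-\omega(|\Delta|)}$. Since $K^1\cap T^0=\{\pm1\}\subseteq U$, the kernel of $H\to\Cl/\Cl[2]$ is
$$T^0/U\cong\prod_{p\mid d,\ p\nmid2s}\Z/p\Z\ \times\ \prod_{p\mid2s}T_p^0/U_p .$$
For $H^0$ the second product is absent. The bound on $H[M]$ follows at once, and the orders follow from $h_d=\sqrt{|\Delta|}\,L(1,\chi_d)/\pi$. Finally, $\Theta_p(e)$ meets at most $2e+1$ cosets of $T_p^0$.
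$\Cox$

\medskip
The next lemma will be applied to the small prime factors of $n$.

\begin{lem}\label{lem:distinct}
Fix $s$. For large $d$ there is a set $\B_d$ of positive integers satisfying
$$\sum_{b\in\B_d,\ b\le X}\frac1b\le d^{o(1)}\left(d^{-1/10}+d^{-1/2}\log X\right)\qquad(X\ge1)$$
with the following property. Let $m_0$ be a product of distinct split primes not dividing $2s$, with no divisor in $\B_d$. Then the $2^{\omega(m_0)}|\Theta|$ elements $\iota(\vartheta)+\sum_{p\mid m_0}\pm g_p$, for $\vartheta\in\Theta$, are distinct.
\end{lem}

\noindent{\sc Proof:}
Suppose that two of the elements agree, and let $b$ be the product of the primes at which their signs differ. The quotient of the corresponding elements of $\T$ lies in $\theta U$ for some $\theta\in K^1\setminus U$. Then $s^2b^2\theta$ is an algebraic integer outside $\Q$. Hence $s^2b^2\ge\sqrt d/2$, and so $b>d^{1/5}$ for large $d$.

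Moreover $2\sum_{p\mid b}\pm g_p\in\iota(\Theta)-\iota(\Theta)$ for some choice of signs. Projecting to $\Cl/\Cl[2]$, we see that $b$ is the norm of an ideal in one of at most $|\Theta|^2|\Cl[2]|^2=d^{o(1)}$ classes, which depend only on $s$ and $d$. Let $\B_d$ be the set of all such norms exceeding $d^{1/5}$. Counting lattice points for a reduced form shows that a class contains $O(X/\sqrt d+\sqrt X)$ ideals of norm at most $X$. Partial summation completes the proof.
$\Cox$

\medskip
It remains to describe $H/2H$. Fix $w\ge2$, let $\Sigma$ be the set of primes up to $w$, and let
$$\loc:\Q^\times/\Q^{\times2}\to\Lambda:=\prod_{p\in\Sigma}\Q_p^\times/\Q_p^{\times2}$$
be the natural map. Write $[a,b]_p\in\F_2$ for the additive Hilbert symbol, and put $[a,b]_\Sigma:=\sum_{p\in\Sigma}[a,b]_p$.

Let $\Sel(d)$ be the $\F_2$-vector space of squarefree $e>0$ such that every prime factor of $e$ lies in $\Sigma$ or divides $d$, and $[e,d]_p=0$ for all $p\mid d$ outside $\Sigma$. The {\bf type} of $d$ consists of $\loc(d)$ and the isomorphism class of $\Sel(d)$ as a vector space with a linear map to $\Lambda$. There are finitely many types of each dimension.

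\begin{lem}\label{lem:type}
Suppose $w\ge2s$, and put $N_c:=\#\{\vartheta\in\Theta:\iota(\vartheta)\in c\}$ for $c\in H/2H$. Then $|H/2H|$ and the multiset of the numbers $N_c$ depend only on $s$ and the type of $d$.
\end{lem}

\noindent{\sc Proof:}
A character of $\T/K^1$ of order at most two pulls back under $a\mapsto a/\bar a$ to a real idele class character $\psi$ of $K$ which is trivial on the ideles of $\Q$. Then $\psi(\bar a)=\psi(a)$. By class field theory, $\psi$ is the composite of the norm with an idele class character of $\Q$, and the latter is real because $\psi$ kills the ideles of $\Q$. Thus the characters in question are
$$\psi_e(a/\bar a)=\prod_p(-1)^{[e,\,a_p\bar a_p]_p},$$
where $e\in\Q^\times/\Q^{\times2}$ is determined up to multiplication by $-d$. We make $e$ unique by taking it positive and squarefree.

Let $p\notin\Sigma$. If $p\nmid d$, then $\psi_e$ kills $U_p$ exactly when $p\nmid e$. If $p\mid d$, then $U_p$ is the product of $\{\pm1\}$ and a pro-$p$ group, and $-1=a/\bar a$ for $a=\sqrt{-d}$. In this case $\psi_e$ kills $U_p$ exactly when $[e,d]_p=0$.

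The dual of $H/2H$ is therefore the set of $e\in\Sel(d)$ for which $\psi_e$ kills $\prod_{p\in\Sigma}U_p$. This condition, and the values of $\psi_e$ on $\Theta$, depend only on $s$, $\loc(d)$ and $\loc(e)$.
$\Cox$

\section{Computation of the averages over $d$}

We begin with Euler products. Define
$$R_w(d):=\Big|\sum_{p>w}\frac{\chi_d(p)}p\Big|+\sum_{p\mid d,\ p>w}\frac1p,\qquad E_d:=\exp(2R_1(d)).$$
Then $E_d\ge1$ and $L(1,\chi_d)^{\pm1}\ll E_d$. For a function $\Phi$ of $d$, put
$$\E_X\Phi:=\frac1{X(\log X)^{z-1}}\sum_{d\le X}z^{\omega(d)}\Phi(d).$$

\begin{lem}\label{lem:euler}
For each fixed $B>0$ we have $\E_XE_d^B\ll_B1$. Moreover
$$\limsup_{X\to\infty}\E_X\min(1,R_w(d))\ll w^{-1/2}.$$
\end{lem}

\noindent{\sc Proof:}
By~\cite[Proposition~2.2]{GS}, there is an absolute constant $A_0$ such that, with $Z:=(\log X)^{A_0}$, we have $\sum_{p>Z}\chi_d(p)/p=o(1)$ for all but $O(X^{1/2})$ values of $d\le X$. The exceptions are negligible, because $z^{\omega(d)}E_d^B\le X^{o(1)}$ by Siegel's theorem. The other $d$ satisfy $E_d\ll(\log\log X)^{O(1)}$.

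Put $Q:=(\log X)/10$. Then $\sum_{p\mid d,\,p>Q}1/p\le\omega(d)/Q=o(1)$. Expanding the power and separating the square products of primes from the others gives, for fixed $r$,
$$\sum_{n\le X}\Big(\sum_{Q<p\le Z}\frac1p\Big(\frac{-n}p\Big)\Big)^{2r}\ll_rXQ^{-r}.$$
So the inner sum exceeds $Q^{-1/4}$ in absolute value for only $O_r(XQ^{-r/2})$ integers. For large $r$ these are negligible as well, by Cauchy--Schwarz and~\eqref{eq:shiu}. We may therefore restrict both sums defining $R_w$ to $p\le Q$.

Let $P:=\prod_{p\le Q}p=X^{1/10+o(1)}$, and write $d=d_1d_2$ with $d_1=(d,P)$. By~\eqref{eq:shiu}, a given $d_1$ and a given class of $d_2$ modulo $P$ receive $\E_X$-mass
$$\ll\frac{z^{\omega(d_1)}}{d_1\,\varphi(P)\,(\log Q)^z}\,.$$
Hence the law of $(\chi_d(p))_{2<p\le Q}$ is at most a constant times the law of independent symmetric variables $\xi_p\in\{-1,0,1\}$ with $\P(\xi_p=0)=z/(p+z)$. For these variables, $\sum_p\xi_p/p$ and $\sum_p\one_{\xi_p=0}/p$ have bounded exponential moments of every order. Their parts with $p>w$ have mean absolute value $O(w^{-1/2})$.
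$\Cox$

\begin{lem}[number of usable fields]\label{lem:count}
Fix $w$. There are constants $\gamma_\ty\ge0$, indexed by the types, whose sum $\gamma$ is finite and positive, such that the following holds for fixed $u>0$ as $k\to\infty$. The number of $d$ with $d\le uz^{k+\omega(d)}$ is $(\gamma u+o(1))z^kk^{z-1}$, and the number of these having type $\ty$ is $(\gamma_\ty u+o(1))z^kk^{z-1}$.
\end{lem}

\noindent{\sc Proof:}
Fix $\delta\in\Lambda$. The condition $\loc(d)=\delta$ determines which primes of $\Sigma$ divide $d$. Let $\D(X,j)$ be the set of $d\le X$ with $\omega(d)=j$ that are divisible by exactly these primes of $\Sigma$. The Sathe--Selberg formula (see~\cite[Section~7.4]{MV}) gives a constant $c_\delta>0$ such that
\begin{equation}\label{eq:SS}
|\D(X,j)|\sim c_\delta\frac X{\log X}\frac{(\log\log X)^{j-1}}{(j-1)!}\qquad\text{when } j\sim z\log\log X .
\end{equation}
Let $\Lambda^0\subseteq\Lambda$ be the group of unit classes. For $\lambda\in\Lambda^r$, let $N_\lambda(d)$ count the linearly independent tuples $(e_1,\ldots,e_r)$ in $\Sel(d)$ with $\loc(e_a)=\lambda_a$ for all $a$.

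\begin{lem}\label{lem:moments}
Fix $r\ge0$ and $\lambda\in\Lambda^r$, and let $X\to\infty$ with $j\sim z\log\log X$. The mean of $\one_{\loc(d)=\delta}N_\lambda(d)$ over $\D(X,j)$ tends to $2^r|\Lambda^0|^{-r-1}$ if $[\lambda_a,\delta]_\Sigma=0$ for all $a$, and to zero otherwise.
\end{lem}

We postpone the proof of this. The case $r=0$ says that $\loc(d)=\delta$ has limiting probability $1/|\Lambda^0|$. Condition on this event. Every moment of $|\Sel(d)|$ is then bounded. So the laws of the type are tight, and under every subsequential limit the means of the $N_\lambda$ are the same numbers, all at most one.

These means determine the limit. To see this, let $G$ be a random space with a limiting law. The expected number of its $r$-dimensional subspaces is at most $|\Lambda|^r/|GL_r(\F_2)|\ll|\Lambda|^r2^{-r^2}$. For an isomorphism class $\ty$ of dimension $a$, M\"obius inversion in the lattice of subspaces gives
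$$\one_{G\in\ty}=\sum_{b\ge0}(-1)^b2^{b(b-1)/2}\,\#\{G_1\subseteq G_2\subseteq G:\ G_1\in\ty,\ \dim G_2=a+b\}.$$
Each $G_2$ contains at most $2^{a(a+b)}$ choices of $G_1$, so the series converges absolutely in mean. Choosing bases expresses each term as a linear combination of the $N_\lambda$. The limit is therefore unique, and the type converges in law.

Now put $\mu:=\log(k\log z)$. For $|j-z\mu|\le\mu^{2/3}$, apply~\eqref{eq:SS} with $X=uz^{k+j}$. Since $\log\log X=\mu+O(k^{-1}\log k)$, we get
$$\sum_j|\D(uz^{k+j},j)|\sim c_\delta\frac{uz^{k+1}}{k\log z}\sum_j\frac{(z\mu)^{j-1}}{(j-1)!}\sim c_\delta\,uz^{k+1}(k\log z)^{z-1}.$$
The inequality $d\le uz^{k+\omega(d)}$ forces $\omega(d)=O(k)$. For each remaining $j$, the Hardy--Ramanujan inequality bounds the count by $O(z^{k+j}(\mu+O(1))^{j-1}/((j-1)!\,k))$. These bounds sum to $o(z^kk^{z-1})$. Combining this with the limit law of the type, and summing over $\delta$, proves Lemma~\ref{lem:count} subject to Lemma~\ref{lem:moments}.
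$\Cox$

\medskip
\noindent{\sc Proof of Lemma}~\ref{lem:moments}:

\noindent\underline{Reduction to independent symbols.}
We have $N_\lambda(d)\le2^{rj}\le(\log X)^{2r}$ and $|\D(X,j)|\ge X/\log X$. We may therefore discard $O(X(\log X)^{-A})$ values of $d$, where $A$ is large in terms of $r$ and $w$. By Lemma~\ref{lem:box} we may work in a single box. Let $p_1<\cdots<p_J$ be the prime factors of $d$ outside $\Sigma$. The first $j_0$ of them, the {\em small} ones, are at most $Y=\exp((\log X)^\ee)$ and are fixed. The other $j_1$, the {\em large} ones, are independent.

By~\eqref{eq:shiu}, for fixed $B>1$ and $\ee'>0$, the number of $d\le X$ with $j_0>\ee'\log\log X$ is $O(X(\log X)^{\ee B-\ee'\log B})$. Choosing in turn $\ee'$ small, $B$ large and $\ee$ small, we may assume that
\begin{equation}\label{eq:j0}
j_1\ge\log\log X,\qquad 2^{rj_0}(1-2^{-r})^{j_1}=o(1).
\end{equation}

The {\em data} of $d$ are the classes $\loc(p_i)\in\Lambda^0$ and the Legendre symbols $(p_l/p_i)$ with $l<i$, for all large $p_i$. We claim that, after discarding further boxes, every nontrivial character of the data has mean $O((\log X)^{-A})$. We use Heath-Brown's estimate~\cite[Lemma~4]{HB}: for coefficients of modulus at most one, supported on odd squarefree integers,
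\begin{equation}\label{eq:HB}
\sum_{M<m\le2M}\ \sum_{N<n\le2N}a_mb_n\Big(\frac nm\Big)\ll MN\min(M,N)^{-1/32}.
\end{equation}

If the character involves a symbol between two large primes, fix all the other primes. Then~\eqref{eq:HB} bounds the mean by $Y^{-1/32}(\log X)^{O(1)}$.

Otherwise the character is a product of independent factors $\psi(p_i)(e/p_i)$, at least one of them nontrivial. Here $\psi$ is a character of $\Lambda^0$ and $e$ is a product of small primes. When $e\le(\log X)^{A'}$, the Siegel--Walfisz theorem gives the claim. Call an odd squarefree $e\in((\log X)^{A'},X]$ {\em bad} if, for some $\psi$, the mean of $\psi(p)(e/p)$ over the primes of some interval meeting $[1,X]$ exceeds $(\log X)^{-A}$ in absolute value. Summing~\eqref{eq:HB} over the intervals and over dyadic ranges of $e$ gives
$$\sum_{e\text{ bad}}\frac1e\ll(\log X)^{O_A(1)-A'/32}.$$
For large $A'$ we may thus discard the boxes whose fixed part has a bad divisor. This proves the claim.

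The condition $\loc(e_a)=\lambda_a$ prescribes which primes of $\Sigma$ divide $e_a$. A candidate tuple is therefore given by a {\em pattern} $v_1,\ldots,v_J\in\F_2^r$, where $v_{ia}$ is the exponent of $p_i$ in $e_a$. Once the pattern and all the $\loc(p_i)$ are specified, quadratic reciprocity shows that membership in $\Sel(d)$ is a system of affine conditions on the data. The Fourier coefficients of the indicator of an affine subspace have absolute sum one. Replacing the data by uniformly random data therefore changes the required mean by $O(2^{rj}|\Lambda^0|^j(\log X)^{-A})=o(1)$. We make this replacement.

\noindent\underline{Generic patterns.}
Call a pattern generic if every vector of $\F_2^r$ occurs as $v_i$ for some large $p_i$. There are $(1+o(1))2^{rJ}$ generic patterns, and their tuples are linearly independent. Put $\xi_{ia}:=[e_a,d]_{p_i}$. We need the probability that all the vectors $\xi_i\in\F_2^r$ vanish.

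Since $[-d,d]_p=0$, the bit $\xi_{ia}$ is the additive Legendre symbol at $p_i$ of the unit $e_a(-d/p_i^2)^{v_{ia}}$. Condition on all the $\loc(p_i)$. One fair bit remains for each pair $\{i,l\}$ containing a large prime, and changing it adds $v_i+v_l$ to both $\xi_i$ and $\xi_l$. So $(\xi_i)$ is uniform on a coset of a subspace of $(\F_2^r)^J$. The annihilator of this subspace consists of the $(c_i)$ such that
$$\langle c_i+c_l,\,v_i+v_l\rangle=0\qquad\text{for all such pairs }\{i,l\}.$$

If $v_i=v_{i'}$, then $c_i+c_{i'}$ is orthogonal to $v_i+v_l$ for every large $p_l$, and genericity gives $c_i=c_{i'}$. Hence $c_i=c+f(v_i)$ for a vector $c$ and a function $f$ with $f(0)=0$. The conditions become $\langle f(v),v\rangle=0$ and $\langle f(v),v'\rangle=\langle f(v'),v\rangle$, which say that $f$ is linear and alternating. The annihilator thus has dimension $r+\binom r2$, and a basis is given by the left sides of
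\begin{align}
\sum_i\xi_{ia}&=[e_a,d]_\Sigma,\label{eq:rec1}\\
\sum_i(v_{ib}\xi_{ia}+v_{ia}\xi_{ib})&=[e_a,e_b]_\Sigma+\sum_iv_{ia}v_{ib}\frac{p_i-1}2\qquad(a<b).\label{eq:rec2}
\end{align}
Both identities are the product formula for the Hilbert symbol. For the second, use
$[e_a,e_b]_{p_i}=v_{ib}\xi_{ia}+v_{ia}\xi_{ib}+v_{ia}v_{ib}(p_i-1)/2$.
Consequently all the $\xi_i$ vanish with conditional probability $2^{-rJ+r+\binom r2}$ if the right sides vanish, and with conditional probability zero otherwise.

The functions $1$, $v_{ia}$ and $v_{ia}v_{ib}$ $(a<b)$ of a large index $i$ are linearly independent. The corresponding linear combinations of the $\loc(p_i)$ are therefore independent and uniform on $\Lambda^0$. So the conditions $\loc(d)=\delta$ and $\loc(e_a)=\lambda_a$ have joint probability $|\Lambda^0|^{-r-1}$. Given them, the right sides of~\eqref{eq:rec2} vanish with probability $2^{-\binom r2}$, and those of~\eqref{eq:rec1} equal $[\lambda_a,\delta]_\Sigma$. The generic patterns therefore contribute the stated limit.

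\noindent\underline{Other patterns.}
There are at most $2^r2^{rj_0}(2^r-1)^{j_1}$ of these. By~\eqref{eq:j0}, it is enough to show that any linearly independent tuple lies in $\Sel(d)$ with probability $O_r(2^{-rj_1})$.

Change basis so that $e_{h+1},\ldots,e_r$ span the subspace of elements whose exponent is the same at all large primes. Multiplying these by $-d$ where necessary, and removing squares, gives numbers $e_a'$ free of large primes. They remain independent modulo squares, because the $e_a$ are positive. Each $e_a'$ must be a quadratic residue modulo every large prime. This has probability $2^{-(r-h)j_1}$ and involves no symbol between two large primes.

The vectors $(v_{i1},\ldots,v_{ih})$, for large $p_i$, affinely span $\F_2^h$. Choose a set $I$ of $h+1$ large indices whose vectors already do so. Condition on all the data except the symbols joining $I$ to the other large indices. The vectors $(\xi_{i1},\ldots,\xi_{ih})$, for large $i\notin I$, are then independent and uniform. They all vanish with probability $2^{-h(j_1-h-1)}$, which gives the required bound.
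$\Cox$

\section{Quenched estimates and the proof of Theorem~\ref{th:main}}

From now on $\ee:=10^{-3}$ and $y:=\exp((\log x)^\ee)$. By the Siegel--Walfisz theorem,
\begin{equation}\label{eq:tail}
\sum_{y<p\le X}\frac{\chi(p)}p=o(1)
\end{equation}
uniformly in $X$ and in nonprincipal $\chi$ of modulus at most $(\log x)^3$.

We first remove three sets of size $o(\N)$. There are $O(x/\sqrt{\log x})$ integers up to $x$ whose core exceeds $\log x$. Next, writing the two summands as $a^3u^2$ and $b^3v^2$ shows that the sets $\V_d$ with $d>\log x$ together contain at most
$$x\sum_{ab>\log x}(ab)^{-3/2}\ll\frac{x\ell}{\sqrt{\log x}}$$
integers up to $x$. Finally, no odd inert prime divides a member of $\V_d$ exactly once. By~\eqref{eq:shiu} and~\eqref{eq:tail}, the sets with $d<(\log x)^{1/4}$ therefore contain $O(x(\log x)^{-1/4+\ee})$ integers up to $x$. We may assume from now on that
\begin{equation}\label{eq:range}
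s\le\log x,\qquad(\log x)^{1/4}\le d\le\log x .
\end{equation}

Let $V(s,k,d)$ count the $n=sm\le x$ in $\V_d$ having core $s$ and $\omega(m)=k$. Define
$$t=t(k,d):=2^{k+\omega(d)}d^{-3/2},\qquad W:=\{k:|k-\kappa\ell|\le\ell^{2/3}\}.$$
Thus $t$ compares $2^k$ with the order of $H$, and $W$ is the window in which we hold $k$.

Let $f=f_{s,d}$ be the multiplicative function supported on squarefree integers with
$$f(p)=\begin{cases}1&\text{if }p>y,\\2&\text{if }p\le y,\ p\nmid2s\text{ and }\chi_d(p)=1,\\0&\text{otherwise.}\end{cases}$$
Let $M(k)=M_{s,d}(k)$ be the sum of $f(m)$ over $m\le x/s$ with $\omega(m)=k$. Put
$$A_{s,d}(\zeta):=\frac1{\Gamma(\zeta)}\prod_p\Big(1+\frac{\zeta f(p)}p\Big)\Big(1-\frac1p\Big)^\zeta,\qquad
\pi_k:=e^{-\kappa\ell}\frac{(\kappa\ell)^k}{k!}\,.$$
By~\eqref{eq:tail} we have $A_{s,d}(\zeta)\ll s^{1/100}E_d$ for $|\zeta|\le2$.

\begin{lem}[tilting]\label{lem:tilt}
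Uniformly in~\eqref{eq:range} and in $k$,
\begin{align}
\kappa^kM(k)&=\frac xs(\log x)^{\kappa-1}\left(A_{s,d}(\kappa)\pi_k+O(s^{1/100}E_d/\ell)\right),\label{eq:M1}\\
\sum_{k\notin W}\kappa^kM(k)&\ll\frac xs(\log x)^{\kappa-1}s^{1/100}E_d\exp(-\ell^{1/3}/2).\label{eq:M2}
\end{align}
\end{lem}

\noindent{\sc Proof:}
We use Selberg's theorem~\cite[Theorem~7.18]{MV}. Let $|\zeta|\le2$, and let $a$ be the Dirichlet convolution of the generalized divisor function $\tau_\zeta$ with a function $b$. Then
$$\sum_{m\le X}a(m)=X(\log X)^{\zeta-1}\Big(\frac1{\Gamma(\zeta)}\sum_m\frac{b(m)}m+O\Big(\frac1{\log X}\sum_m\frac{|b(m)|(\log3m)^5}m\Big)\Big).$$
Take $a(m)=f(m)\zeta^{\omega(m)}$. Then $b(p)=\zeta(f(p)-1)$ has modulus at most $2$ and vanishes for $p>y$, while $b(p^e)\ll e^2$. Since $(\log3m)^5\ll(\log y)^5m^{1/\log y}$, the last sum is $O((\log y)^7)$. Hence
$$\sum_kM(k)\zeta^k=\frac xs(\log x)^{\zeta-1}\left(A_{s,d}(\zeta)+O((\log x)^{-1/2})\right).$$

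Extract the coefficient of $\zeta^k$ on the circle $\zeta=\kappa e^{i\phi}$, $|\phi|\le\pi$. Replacing $A_{s,d}(\zeta)$ by $A_{s,d}(\kappa)$ gives the main term of~\eqref{eq:M1}. By Cauchy's estimate the replacement costs $O(s^{1/100}E_d|\phi|)$, and $\int|\phi|e^{\kappa\ell(\cos\phi-1)}\,d\phi\ll1/\ell$. For~\eqref{eq:M2}, apply Markov's inequality with $\zeta=\kappa\exp(\pm\ell^{-1/3})$.
$\Cox$

\medskip
We bound $\pi_k$ by a slowly varying function. Put
$$\rho(u):=\ell^{-1/2}\Big(1+\frac{|u-\kappa\ell|}{\sqrt\ell}\Big)^{-2},\qquad\nu_k:=\ell^{1-z}z^{-k}\rho(k).$$
Then $\sum_k\rho(k)\ll1$, and $\pi_k+1/\ell\ll\rho(k)$ for $k\in W$.

\begin{lem}\label{lem:majorant}
Suppose that $\Phi\ge0$ and that $\E_X\Phi^2\le a^2$ for $(\log x)^{1/4}\le X\le2\log x$. Then, with $d$ as in~\eqref{eq:range},
$$\sum_{k,d}\nu_k\,\Phi(d)\min(t^{1/2},t^{5/6})\ll a .$$
\end{lem}

\noindent{\sc Proof:}
We have $z^{-k}=t^{-2/3}z^{\omega(d)}/d$ and $k=\frac32\log_2d-\omega(d)+\log_2t$, where $\log_2$ is the logarithm to base two. Also $\rho(u+v)\le\rho(u)(1+|v|/\sqrt\ell)^2$. For fixed $d$, the factor $\min(t^{-1/6},t^{1/6})$ decays geometrically in $k$ on both sides of $t=1$. The sum over $k$ is therefore
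$$\ll\ell^{1-z}\,\frac{z^{\omega(d)}}d\,\Phi(d)\Big(1+\frac{\omega(d)}{\sqrt\ell}\Big)^2\rho\big(\tfrac32\log_2d\big).$$
By~\eqref{eq:shiu}, $\E_X\exp(\omega(d)/\sqrt\ell)\ll1$ for $X\le2\log x$. By Cauchy--Schwarz, the range $X/2<d\le X$ then contributes $O(a\,\rho(\frac32\log_2X))$. Now sum over powers of two $X$.
$\Cox$

\medskip
\noindent{\sc Proof of Theorem}~\ref{th:main}:

\noindent\underline{The coupling.}
Apply Lemma~\ref{lem:box} with $X=x$ and $A=9$, so that $Y=y$. Discard also the $O(x(\log x)^{-9})$ integers with no prime factor above $y$. For $n=sm$, let $m_0$ be the product of the primes $p\le y$ dividing $m$, and put $k_0:=\omega(m_0)$ and $k_1:=k-k_0\ge1$. The quantities $s$, $m_0$ and $k_1$ are constant on each box.

Choose a uniform prime $p$ from one of the intervals and, if it splits, choose one of the two primes above it at random. By Lemmas~\ref{lem:SW} and~\ref{lem:size}(i), the following holds up to an error $O((\log x)^{-10})$ in total variation: $p$ splits with probability $1/2$, and the resulting element $\pm g_p$ is then uniform on $H^0$. For fixed $s$ the same is true of $H$.

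Since $2^{-k}f(m)$ equals $2^{-k_1}$ when all primes of $m_0$ split, and is zero otherwise, Lemma~\ref{lem:criterion} gives, for fixed $s$,
\begin{equation}\label{eq:couple}
V(s,k,d)=2^{-k}\sum_{\substack{m\le x/s\\ \omega(m)=k}}f(m)P(m)+O(x(\log x)^{-9}).
\end{equation}
Here $P(m)$ is the probability that some signed sum of $k_1$ independent uniform elements of $H$ lies in
$$S:=\iota(\Theta)+\Big\{\sum_{p\mid m_0}\pm g_p\Big\}.$$
Working instead in $H^0$, a union bound and Lemma~\ref{lem:size}(iii) give, uniformly in $s$,
\begin{equation}\label{eq:upper}
V(s,k,d)\ll2^{-k}M(k)\min(1,C_sE_dt)+x(\log x)^{-9},\qquad C_s:=\tau(s^2)\rad(s).
\end{equation}
There are $O((\log x)^3)$ triples $(s,k,d)$, so we omit the terms $x(\log x)^{-9}$ from now on.

\noindent\underline{Reduction to a fixed core.}
Put $b_s:=C_s^{5/6}s^{-99/100}$. The sum of $b_s$ over all cores converges, because its Euler factor at an odd prime is $1+O(p^{-1.1})$. Using $\min(1,u)\le u^{2/3}$ in~\eqref{eq:upper}, followed by~\eqref{eq:M2} and Lemma~\ref{lem:euler}, we find that the triples with $k\notin W$ contribute
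$$\ll x(\log x)^{\kappa-1}e^{-\ell^{1/3}/2}\sum_sb_s\sum_{d\le\log x}\frac{z^{\omega(d)}E_d^2}d=o(\N).$$
For $k\in W$, the identity $2^{-k}=\kappa^kz^{-k}$ and~\eqref{eq:M1} give
\begin{equation}\label{eq:upper2}
\frac{V(s,k,d)}{\N}\ll s^{-99/100}\nu_kE_d\min(1,C_sE_dt)\le b_s\,\nu_kE_d^2\min(t^{1/2},t^{5/6}).
\end{equation}
By Lemmas~\ref{lem:euler} and~\ref{lem:majorant}, the sum of this over $k$ and $d$ is $O(b_s)$.

Let $V_s(x)$ count the members of $\V\cap[1,x]$ with core $s$. It is now enough to show that $V_s(x)/\N$ converges for each $s$, and that the limit is positive for $s=1$. The constant $C$ is then the sum of these limits.

\noindent\underline{Regular pairs.}
Fix $s$, on which implied constants may now depend, and fix $\eta>0$. We choose three large constants in the order $B$, $w$, $D$. Let $E_d'$ be defined like $E_d$, but with both sums restricted to $p\le w$. It depends only on the type of $d$. Call $(k,d)$, with $k\in W$, {\bf regular} if
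\begin{enumerate}[(R1)]
\item $1/B\le t\le B$;
\item $R_w(d)\le w^{-1/4}$;
\item $E_d'\le B$ and $\dim\Sel(d)\le D$.
\end{enumerate}
Condition (R1) forces $d=z^{k+o(k)}=(\log x)^{\kappa\log z+o(1)}$, which lies in the range~\eqref{eq:range}. Condition (R2) gives $E_d\asymp E_d'$. We claim that, for suitable $B,w,D$ and large $x$,
\begin{equation}\label{eq:irregular}
\sum_{k\in W,\ (k,d)\text{ not regular}}\nu_kE_d^2\min(1,t)\le\eta .
\end{equation}

To see this, apply Lemmas~\ref{lem:euler} and~\ref{lem:majorant} three times. When (R1) fails we have $\min(1,t)\le B^{-1/6}\min(t^{1/2},t^{5/6})$, so these pairs contribute $O(B^{-1/6})$. When (R2) fails, take $\Phi=E_d^2\one_{R_w(d)>w^{-1/4}}$. Cauchy--Schwarz gives $\E_X\Phi^2\ll w^{-1/8}$, so these pairs contribute $O(w^{-1/16})$. When (R2) holds but $E_d'>B$, take $\Phi=E_d^3/B$ to get $O(1/B)$.

The remaining pairs satisfy (R1), $E_d\ll B$ and $\dim\Sel(d)>D$. By Lemma~\ref{lem:count} they contribute $O_B(\sum_{\dim\ty>D}\gamma_\ty)+o(1)$. This proves~\eqref{eq:irregular}. By~\eqref{eq:upper2}, the pairs that are not regular account for $O(\eta\N)$ integers.

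\noindent\underline{The regular sets are almost disjoint.}
If $n\in\V_d\cap\V_{d'}$ with $d\ne d'$, then each prime of $m$ splits in both fields. Weight $m$ by $(4\kappa)^{\omega(m)-k}$, and apply~\eqref{eq:shiu} together with~\eqref{eq:tail} for $\chi_d$, $\chi_{d'}$ and $\chi_d\chi_{d'}$. The number of such $n\le x$ with $\omega(m)=k$ is
$$\ll(4\kappa)^{-k}\,x(\log x)^{\kappa-1+3\ee}.$$
For given $k$ there are at most $z^{2k+o(k)}$ choices of regular $d$ and $d'$. Now $z^2/(4\kappa)=2^{-1/3}$, and $2^{-k/3}\le(\log x)^{-0.18}$ for $k\in W$. The overlaps therefore total $o(\N)$, and
\begin{equation}\label{eq:sum}
V_s(x)=\sum_{(k,d)\text{ regular}}V(s,k,d)+O(\eta\N).
\end{equation}

\noindent\underline{Applying the model.}
Let $(k,d)$ be regular. Call $m$ {\em bad} if $k_0>\ell/4$ or if $m_0$ has a divisor in $\B_d$. We bound the sum of $\kappa^{\omega(m)}f(m)$ over bad $m\le x$.

For the first kind, insert the factor $2^{k_0-\ell/4}\ge1$. Then~\eqref{eq:shiu} gives $O(x(\log x)^{\kappa-1+3\ee-0.17})$. Any other bad $m$ has a squarefree divisor $b\in\B_d$, with $b\le y^\ell$, composed of primes up to $y$. By~\eqref{eq:shiu}, Cauchy--Schwarz and Lemma~\ref{lem:distinct}, these contribute
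$$\ll x(\log x)^{\kappa-1+\ee}\sum_b\frac{2^{\omega(b)}}b\ll x(\log x)^{\kappa-1+3\ee}d^{-1/20+o(1)}.$$
Both bounds are $O(x(\log x)^{\kappa-1-1/200})$. By Lemma~\ref{lem:count}, the sum of $z^{-k}$ over regular pairs is at most $\ell^{O(1)}$. Hence the bad $m$ contribute $o(\N)$ in all to the sums~\eqref{eq:couple}, whatever values in $[0,1]$ are assigned to their $P(m)$.

Now suppose that $f(m)\ne0$ and that $m$ is not bad. We check the hypotheses of Theorem~\ref{th:model} for $(H,S,k_1)$. By Lemma~\ref{lem:type} and (R3), $|H/2H|$ is bounded. By Lemma~\ref{lem:size}(ii), $2^{k_1}|S|/|H|\ll tE_d$ is bounded. Since $k_1\ge k/2$, the same lemma gives
$$|H[M]|\ll h_d\le2^{k/3+o(k)}=o(2^{k_1}).$$
All the sums $\sum_{p\mid m_0}\pm g_p$ lie in a single coset $c_0$ of $2H$, so Lemma~\ref{lem:distinct} gives $|S\cap c|=2^{k_0}N_{c-c_0}$. Theorem~\ref{th:model} applies along any sequence of such $(k,d,m)$. Therefore, uniformly,
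$$P(m)=P^*(k,d)+o(1),\qquad P^*(k,d):=\frac1{|H/2H|}\sum_cF\Big(\frac{2^{k-1}N_c}{|2H|}\Big).$$
Combining this with~\eqref{eq:couple}, \eqref{eq:M1} and~\eqref{eq:sum} yields
\begin{equation}\label{eq:final}
\frac{V_s(x)}{\N}=\sum_{(k,d)\text{ regular}}\ell^{1-z}z^{-k}\pi_k\,A_{s,d}(\kappa)P^*(k,d)+O(\eta).
\end{equation}
The error term in~\eqref{eq:M1} contributes only $O_B(|W|/\ell)=o(1)$ here, again by Lemma~\ref{lem:count}.

\noindent\underline{Summing over $d$.}
By (R2) and~\eqref{eq:tail}, truncating the Euler products $L(1,\chi_d)$ and $A_{s,d}(\kappa)$ at $w$ changes each by a factor $1+O(w^{-1/4})$. The truncated products depend only on the type $\ty$ of $d$. Note also that $F(u)\le F(cu)\le cF(u)$ for $c\ge1$. Lemmas~\ref{lem:size}(ii) and~\ref{lem:type} therefore give
$$A_{s,d}(\kappa)P^*(k,d)=\left(1+O(w^{-1/4})\right)G_\ty(t),$$
where $G_\ty$ is a continuous function, independent of $x$, which is $O(B)$ for the types allowed by (R3).

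If $w$ is large in terms of $B$ and $\eta$, we may substitute $G_\ty(t)$ in~\eqref{eq:final} at a cost of $O(\eta)$. We may then drop (R2). Indeed, by Lemma~\ref{lem:majorant} with $\Phi=\one_{R_w(d)>w^{-1/4}}$, this costs $O_B(w^{-1/8})$.

The remaining conditions involve only $t$ and $\ty$, and they allow finitely many types. Since $t^{-2/3}=d/z^{k+\omega(d)}$, Lemma~\ref{lem:count} gives
$$\sum_{\substack{d\text{ of type }\ty\\1/B\le t\le B}}G_\ty(t)=z^kk^{z-1}\Big(\gamma_\ty\int_{B^{-2/3}}^{B^{2/3}}G_\ty(u^{-3/2})\,du+o(1)\Big).$$
We have $k\sim\kappa\ell$ on $W$, and $\sum_{k\in W}\pi_k\to1$. So $V_s(x)/\N$ is eventually within $O(\eta)$ of a constant. As $\eta$ is arbitrary, $V_s(x)/\N$ converges.

\noindent\underline{Positivity.}
Let $s=1$. Then $\Theta$ is not empty, because $1\in\Theta_2(0)$. So $A_{1,d}(\kappa)P^*(k,d)$ is bounded below on regular pairs by a positive constant depending on $B$, $w$ and $D$. By Lemma~\ref{lem:count}, the sum of $\ell^{1-z}z^{-k}\pi_k$ over all pairs with $k\in W$ and $1/2\le t\le2$ has a positive limit. By~\eqref{eq:irregular}, for a small fixed $\eta$ at least half of this comes from regular pairs. The evaluation above then gives $\sum_{\text{regular}}V(1,k,d)\gg\N$. The overlaps total $o(\N)$, so $V_1(x)\gg\N$.
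$\Cox$

\medskip
\noindent{\sc Proof of Theorem}~\ref{th:typical}:
Fix $\eta>0$. The preceding proof shows that all but $O(\eta\N)$ members $n=sm$ of $\V\cap[1,x]$ have a core bounded in terms of $\eta$, lie in exactly one set $\V_d$, and have $(\omega(m),d)$ regular. For these integers $\omega(n)=\kappa\ell+O(\ell^{2/3})$ and $d=(\log x)^{\kappa\log z+o(1)}$. Since $V(x)\asymp\N$, letting $\eta$ tend to zero slowly completes the proof.
$\Cox$

\begin{thebibliography}{PPR16}

\bibitem[BB94]{BB} R.~C. Baker and J.~Br\"udern. On sums of two squarefull numbers. {\em Math. Proc. Cambridge Philos. Soc.}, 116:1--5, 1994.

\bibitem[Blo05]{Bl} V.~Blomer. Binary quadratic forms with large discriminants and sums of two squareful numbers, I and II. {\em J. Reine Angew. Math.}, 569:213--234, 2004; {\em J. London Math. Soc.}, 71:69--84, 2005.

\bibitem[BG06]{BG} V.~Blomer and A.~Granville. Estimates for representation numbers of quadratic forms. {\em Duke Math. J.}, 135:261--302, 2006.

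\bibitem[Erd76]{Er} P.~Erd\H{o}s. Problems and results on number theoretic properties of consecutive integers and related questions. In {\em Proc. Fifth Manitoba Conference on Numerical Mathematics}, pages 25--44, 1976.

\bibitem[EH78]{EH} P.~Erd\H{o}s and R.~R. Hall. Some new results in probabilistic group theory. {\em Comment. Math. Helv.}, 53:448--457, 1978.

\bibitem[ER65]{ER} P.~Erd\H{o}s and A.~R\'enyi. Probabilistic methods in group theory. {\em J. Analyse Math.}, 14:127--138, 1965.

\bibitem[FK07]{FK} \'E.~Fouvry and J.~Kl\"uners. On the 4-rank of class groups of quadratic number fields. {\em Invent. Math.}, 167:455--513, 2007.

\bibitem[Ger84]{Ge} F.~Gerth. The 4-class ranks of quadratic fields. {\em Invent. Math.}, 77:489--515, 1984.

\bibitem[GS03]{GS} A.~Granville and K.~Soundararajan. The distribution of values of $L(1,\chi_d)$. {\em Geom. Funct. Anal.}, 13:992--1028, 2003.

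\bibitem[GrS24]{GrS} B.~Green and K.~Soundararajan. Covering integers by $x^2+dy^2$. arXiv preprint, 2024.

\bibitem[HB93]{HB} D.~R. Heath-Brown. The size of Selmer groups for the congruent number problem. {\em Invent. Math.}, 111:171--195, 1993.

\bibitem[IK04]{IK} H.~Iwaniec and E.~Kowalski. {\em Analytic Number Theory}. American Mathematical Society, 2004.

\bibitem[MT26]{MT} J.~Ma and Q.~Tang. An Erd\H{o}s problem on random subset sums in finite abelian groups. arXiv:2602.05768, 2026.

\bibitem[MV07]{MV} H.~L. Montgomery and R.~C. Vaughan. {\em Multiplicative Number Theory I. Classical Theory}. Cambridge University Press, 2007.

\bibitem[Odo81]{Od} R.~W.~K. Odoni. A problem of Erd\H{o}s on sums of two squarefull numbers. {\em Acta Arith.}, 39:145--162, 1981.

\bibitem[PPR16]{PPR} R.~Pemantle, Y.~Peres and I.~Rivin. Four random permutations conjugated by an adversary generate $S_n$ with high probability. {\em Random Structures Algorithms}, 49:409--428, 2016.

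\bibitem[Shi80]{Sh} P.~Shiu. A Brun--Titchmarsh theorem for multiplicative functions. {\em J. Reine Angew. Math.}, 313:161--170, 1980.

\bibitem[Smi17]{Sm} A.~Smith. $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture. arXiv:1702.02325, 2017.

\bibitem[Woo17]{Wo} M.~M. Wood. The distribution of sandpile groups of random graphs. {\em J. Amer. Math. Soc.}, 30:915--958, 2017.

\end{thebibliography}
\end{document}
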